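# The non-Hermitian BBP transition: the critical law, the origin of the outlier, and an exact duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how a complex outlier is born when a Wigner matrix receives a non-Hermitian perturbation of finite rank. At the threshold, the extreme eigenvalues converge to the zeros of an explicit random analytic function, on the scale $N^{-1/(2p+1)}$ for a Jordan block of size $p$. In rank one we follow the outlier back to the unperturbed spectrum and find the limit law of its starting point. This answers a question of Dubach and Erdős. We also prove that, for every matrix $A$, the Schur flags of GUE $+\,A$ and of Ginibre $+\,A$ have exactly the same law. This identity yields the Gumbel law conjectured by Fyodorov, Khoruzhenko and Poplavskyi.

## 1. Background

Let $H$ be an $N\times N$ Wigner matrix with limiting spectrum $[-2,2]$. For Hermitian perturbations of finite rank, the birth of an outlier is the BBP transition, whose critical laws are known [2, 4]. For non-Hermitian perturbations, the best results known to me are the following.

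- An eigenvalue $\theta$ of the perturbation with $|\theta|>1$ creates outliers near $\theta+1/\theta$ [13, 16]. Rochet [16] found their fluctuations, of order $N^{-1/(2p)}$ for a Jordan block of size $p$.
- For $H+itvv^*$ with fixed $t\ne1$, all other eigenvalues lie within $N^{-1+o(1)}$ of the real axis [14].
- Dubach and Erdős [5] proved that the outlier is separated from the rest once $t>1+N^{-1/3+\delta}$.
- For the GUE and rank one, Fyodorov, Khoruzhenko and Poplavskyi [10] computed the mean eigenvalue density when $t-1\asymp N^{-1/3}$.

Three problems remained open.

1. What is the law of the extreme eigenvalues at the threshold, and is it universal? The law was unknown even for the GUE in rank one [10].
2. Which eigenvalue of $H$ becomes the outlier as $t$ grows? This was asked in [5]. The survey [6] notes that existing methods do not even show that it starts near $0$.
3. For the GUE and $t\ne1$, is the largest imaginary part, outlier excluded, asymptotically Gumbel? This is conjectured in [10, Remark 1].

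We solve all three. The agreement between the exponent $1/3$ here and in the Hermitian transition was considered coincidental in [10]. Theorem C explains it by an exact symmetry.

Gaussian analytic functions have appeared before for perturbations of i.i.d. matrices [17] and of unitary matrices [7, 8]. The one used here is that of Peres and Virág [15], whose matrix version is due to Krishnapur [11].

## 2. Results

A *Wigner matrix* is real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), with independent centred entries $h_{ab}$, $a\le b$. We assume:

- $\mathbb E|h_{ab}|^2=1/N$ for $a<b$, and also $\mathbb Eh_{ab}^2=0$ if $\beta=2$;
- $\mathbb Eh_{aa}^2=\sigma/N$ for a constant $\sigma>0$;
- $\mathbb E|\sqrt N h_{ab}|^k\le C_k$ for every $k$.

The GUE has density $\propto e^{-N\operatorname{Tr}H^2/2}$. The complex Ginibre matrix has density $\propto e^{-N\operatorname{Tr}X^*X}$.

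Write $\zeta=x+iy$ for points of the upper half-plane $\mathbb H$. With i.i.d. standard complex Gaussians $\xi_k$, define
$$
g(\zeta)=\frac{\sqrt2}{\zeta+i}\sum_{k\ge0}\xi_k\Big(\frac{\zeta-i}{\zeta+i}\Big)^k,
\qquad\text{so that}\qquad
\mathbb E\,g(\zeta)\overline{g(\zeta')}=\frac{i}{\zeta-\overline{\zeta'}}.
$$
Let $\tilde{\mathbf g}$ be an $r\times r$ matrix of independent copies of $g$. Put $\mathbf g=\tilde{\mathbf g}$ if $\beta=2$, and $\mathbf g=(\tilde{\mathbf g}+\tilde{\mathbf g}^T)/2$ if $\beta=1$.

Fix $\omega$ with $|\omega|=1$ and $\operatorname{Im}\omega>0$. Set $E=2\operatorname{Re}\omega$ and $\kappa=2\operatorname{Im}\omega$.

### The critical law

Let $V$ be a deterministic $N\times r$ matrix with $V^*V=I$, real if $\beta=1$. Let $A$ be a fixed complex $r\times r$ matrix having $\omega$ as an eigenvalue. Let $n$ be its algebraic multiplicity, $p$ the size of its largest Jordan block, and $\Pi$ its spectral projection. Define
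$$
\varepsilon=(\beta N/2)^{-1/(2p+1)},\qquad R=(A-\omega)^{p-1}\Pi,
$$
$$
\Phi_\tau(\zeta)=(\tau+i\zeta)^n\det\big(I+(\tau+i\zeta)^{-p}R\,\mathbf g(\zeta)\big),\qquad \tau\in\mathbb R.
$$
This function is holomorphic on $\mathbb H$, because $p\operatorname{rank}R\le n$.

In Theorem A, convergence of points $\zeta_j$ means convergence in law of $\sum_j\varphi(\zeta_j)$ for every bounded continuous $\varphi$ that vanishes on $\{y\le y_0\}$ for some $y_0>0$. Compact support is not required.

**Theorem A.** Let $H$ be a Wigner matrix and $t=1+\tau\varepsilon+o(\varepsilon)$.

1. Almost surely $\Phi_\tau$ has infinitely many zeros, and finitely many in each half-plane $y\ge y_0>0$.
2. There is $\delta>0$ such that the points $(\lambda-E)/(\kappa\varepsilon)$, where $\lambda$ runs over the eigenvalues of $H+tVAV^*$ with $|\lambda-E|<\delta$, converge to the zeros of $\Phi_\tau$. The convergence is joint over finitely many $\tau$.
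3. Suppose $\omega$ is the only eigenvalue of $A$ in $\{|u|\ge1,\ \operatorname{Im}u\ge0\}$. Then the restriction $|\lambda-E|<\delta$ can be dropped. In particular, $\max\operatorname{Im}\lambda/(\kappa\varepsilon)$ converges in law to the height $\mathcal Y_\tau\in(0,\infty)$ of the highest zero of $\Phi_\tau$.
4. For $r=1$ we have $\Phi_\tau=\tau+i\zeta+g$. With $Y=\sum_j y_j$, the correlation functions of its zeros are
$$
\rho_k=\prod_j\frac{e^{-2y_jx_j^2}}{2\pi y_j}\ \prod_{j<l}\Big|\frac{\zeta_j-\zeta_l}{\zeta_j-\bar\zeta_l}\Big|^2\ e^{-2Y(\tau-Y)^2-\frac23(Y^3-\sum y_j^3)}\ \mathbb E\prod_j|\Phi_{\tau-2Y}(\zeta_j)|^2,
$$
and
$$
\mathbb P(\mathcal Y_\tau\le y)=\sum_{k\ge0}\frac{(-1)^k}{k!}\int_{\{\operatorname{Im}\zeta>y\}^k}\rho_k .
$$

The expectation in $\rho_k$ is a finite Wick sum. For $k=1$ the formula reads
$$
\rho_1=\frac1{2\pi y}\Big(\frac1{2y}+x^2+(\tau-3y)^2\Big)e^{-2y(x^2+(\tau-y)^2)}.
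$$
In the variable $2\zeta$, this is the GUE density found in [10].

### The origin of the outlier

Take $r=1$ and $V=v$, so that $\varepsilon=(\beta N/2)^{-1/3}$. As $t\to\infty$, exactly one eigenvalue of $H+t\omega vv^*$ diverges. Let $\lambda_*(t)$, $t\ge0$, be a continuous eigenvalue branch that diverges. If collisions allow several such branches, any measurable choice will do. Thus $\lambda_*(0)$ is the eigenvalue of $H$ that becomes the outlier.

**Theorem B.** Let $F(\zeta)=-i\zeta-g(\zeta)$.

1. Almost surely there is a unique continuous path $\zeta_*:\mathbb R\to\mathbb H$ with $F(\zeta_*(\tau))=\tau$ and $\operatorname{Im}\zeta_*(\tau)\to\infty$ as $\tau\to+\infty$. As $\tau\to-\infty$ it converges to a real point $x_*$. The law of $x_*$ is symmetric and has no atoms.
2. For every Wigner matrix,
$$
\frac{\lambda_*(0)-E}{\kappa\varepsilon}\ \xrightarrow{\ d\ }\ x_* .
$$
3. For all $\delta,D>0$ and large $N$, $\ \mathbb P(|\lambda_*(0)-E|>N^{-1/3+\delta})\le N^{-D}$.

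For $H+itvv^*$ with $\beta=2$, this says that $N^{1/3}\lambda_*(0)\to2x_*$ in law. By eigenvalue rigidity, the index of $\lambda_*(0)$ differs from $N/2$ by order exactly $N^{2/3}$.

Theorems A and B extend by conditioning to random $V$ independent of $H$.

### An exact duality

A matrix $M$ with simple spectrum has $N!$ complete invariant flags. Each corresponds to a unitary $U$, defined up to the phases of its columns, for which $U^*MU$ is upper triangular. The *Schur flag* of $M$ is one of these, chosen uniformly at random.

**Theorem C.** Let $H$ be GUE, $X$ Ginibre, and $A$ any deterministic complex $N\times N$ matrix. The Schur flags of $H+A$ and $X+A$ have the same law. This law is unchanged when $A$ is multiplied by a complex number of modulus one.

Consequently, for any Hermitian $B$ and any $\theta\notin\mathbb R$, we have the identity of multisets
$$
\Big\{\frac{\operatorname{Im}\lambda_j(H+\theta B)}{\operatorname{Im}\theta}\Big\}_{j\le N}\ \overset d=\ \{u_j^*Bu_j\}_{j\le N},\tag{1}
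$$
where the $u_j$ are the unit eigenvectors of the Hermitian matrix $H+|\theta|B$.

Thus the imaginary parts in the non-Hermitian transition are the eigenvector overlaps in the Hermitian one. For example, Theorem A now shows that for GUE $+\,(1+\tau N^{-1/3})vv^*$, the whole family $N^{1/3}|u_j^*v|^2$ converges to $\{2\operatorname{Im}\zeta:\tau+i\zeta+g(\zeta)=0\}$.

**Theorem D.** Let $H$ be GUE and $v$ a unit vector. Fix $\theta\in\mathbb H$ with $\gamma=|\theta|\ne1$, and put
$$
d=\frac{(1-\gamma)^2}{\gamma},\qquad b_N=\log\frac{Nd^{3/2}}{2\sqrt\pi(\log N)^{3/2}}.
$$
Let $\lambda_j$ be the eigenvalues of $H+\theta vv^*$, with the highest one removed if $\gamma>1$. Then the points
$$
N(1-\gamma)^2\,\frac{\operatorname{Im}\lambda_j}{\operatorname{Im}\theta}-b_N
$$
converge, on every half-line $(u_0,\infty)$, to a Poisson process of intensity $e^{-u}du$. Their maximum is asymptotically Gumbel.

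Theorem D is proved only for the GUE, which is the setting of the conjecture. I do not have a closed formula for the law of $x_*$.

### The local law

Let $G(z)=(z-H)^{-1}$, $\eta=\operatorname{Im}z$, and $m(z)=\int(z-x)^{-1}\mu_{sc}(dx)$, where $\mu_{sc}$ is the semicircle law. Then $m+1/m=z$, and $1/m$ maps $\overline{\mathbb H}$ homeomorphically onto $\{|u|\ge1,\operatorname{Im}u\ge0\}$.

Write $\xi\prec\psi$ if $\mathbb P(|\xi|>N^\delta\psi)\le N^{-D}$ for all $\delta,D>0$ and large $N$. We use the following results from [3, §2.2]. The first two hold uniformly in deterministic unit vectors $u,u'$, and simultaneously in $z$.

- **(L1)** $u^*(G-m)u'\prec(N\eta)^{-1/2}$ for $|z|\le5$ and $\eta\ge N^{-1+\delta}$.
- **(L2)** $u^*(G-m)u'\prec N^{-1/2}$ on compact subsets of $\mathbb C\setminus[-2,2]$.
- **(L3)** The eigenvalues $\mu_1\ge\dots\ge\mu_N$ and the semicircle quantiles $\hat\mu_j$ satisfy $\mu_j-\hat\mu_j\prec N^{-2/3}\min(j,N+1-j)^{-1/3}$. Hence $m_N:=N^{-1}\operatorname{Tr}G$ satisfies $m_N-m\prec(N\eta)^{-1}$.

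The normalization in [3] differs from ours by a scalar factor $1+O(1/N)$, which does not affect these bounds.

## 3. Proof of Theorem C

The discriminant of the characteristic polynomial of $M+A$ is a nonzero polynomial in $M$. It cannot vanish on all Hermitian matrices, since they are a real form of $\mathbb C^{N\times N}$. So both matrices have simple spectrum almost surely.

We use the Schur change of variables, as in [9], but integrate out the eigenvalues and keep the flag. Let "low" denote the strictly lower triangular part, and let $\Delta$ be the Vandermonde polynomial. Choose $U$ locally as a smooth function of the flag, and put $b=\operatorname{diag}(U^*AU)$.

The flag is invariant under $H+A$ exactly when
$$
\operatorname{low}(U^*HU)=-\operatorname{low}(U^*AU).
$$
Pairs consisting of $H$ and an invariant flag are therefore parametrized by the flag and by $\xi=\operatorname{diag}(U^*HU)\in\mathbb R^N$.

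Put $T=U^*(H+A)U$, $\Omega=U^*dU$ and $L=\operatorname{low}\Omega$. The entries of $L$ give the invariant volume form on flags. We have
$$
U^*dH\,U=dT+[\Omega,T]=d(U^*HU)+[\Omega,U^*HU].
$$
By the second expression, the diagonal is $d\xi$ plus terms linear in $\Omega$. By the first, the lower part is $\operatorname{low}[L,T]$, because $T$ and $\Omega-L$ are upper triangular. Its $(j,k)$ entry is $(T_{kk}-T_{jj})L_{jk}$ plus multiples of entries of $L$ farther from the diagonal.

The real Jacobian is therefore $|\Delta(b+\xi)|^2$. The map to $H$ is $N!$-to-one almost everywhere, so the Schur flag has density proportional to
$$
\exp\big(-N\|\operatorname{low}(U^*AU)\|_{HS}^2\big)\ \mathbb E|\Delta(b+\xi)|^2,\tag{2}
$$
where the $\xi_j$ are independent real Gaussians of variance $1/N$.

For $X+A$, the free coordinates are the flag and the upper triangular part of $U^*XU$. The Jacobian is the same. Integrating out the strictly upper entries gives (2) again, now with circular complex Gaussians $\xi_j$ of variance $1/N$.

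In both cases $\mathbb E|\xi_j|^2=1/N$ and $\mathbb E\xi_j^2=\varsigma/N$, with $\varsigma=1$ or $0$. Wick's formula gives
$$
\mathbb E\,\Delta(b+\xi)\Delta(b'+\bar\xi)=\exp\Big(\frac1N\nabla_b\cdot\nabla_{b'}+\frac{\varsigma}{2N}\big(\nabla_b^2+\nabla_{b'}^2\big)\Big)\Delta(b)\Delta(b').
$$
Now $\nabla^2\Delta=0$, since it is an antisymmetric polynomial of degree less than $\deg\Delta$. So the right side does not depend on $\varsigma$. Taking $b'=\bar b$ shows that the two flag laws agree.

Since $X+e^{i\phi}A=e^{i\phi}(e^{-i\phi}X+A)$ and $e^{-i\phi}X\overset d=X$, the common law is invariant under $A\mapsto e^{i\phi}A$.

Finally, if $u_j$ are Schur vectors of $H+\theta B$, its eigenvalues are $u_j^*Hu_j+\theta\,u_j^*Bu_j$. Their imaginary parts are $\operatorname{Im}\theta\cdot u_j^*Bu_j$. Rotating $\theta$ to $|\theta|$ gives (1). ∎

## 4. Proof of Theorem D

Let $M=H+\gamma vv^*$ have eigenvalues $\nu_1>\dots>\nu_N$ and unit eigenvectors $u_j$. Put $x_j=N\gamma|u_j^*v|^2$. By (1), it suffices to study the points $d\,x_j-b_N$.

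The density of $M$ is proportional to $\exp(-\frac N2\operatorname{Tr}M^2+N\gamma\,v^*Mv)$. Hence, given $\nu$, the vector $(x_j)$ has density proportional to $\exp(\sum\nu_jx_j)$ on the simplex $\{x_j\ge0,\ \sum x_j=N\gamma\}$.

Let $s_0=\gamma+1/\gamma=2+d$, so that $m(s_0)=\min(\gamma,1/\gamma)$. By interlacing, (L3), (L2) and the equation $v^*G(\nu_1)v=1/\gamma$, with probability tending to one:

- $|\nu_j-\hat\mu_j|\le N^{-1/3}$ for all $j\ge2$;
- $\nu_1=2+o(1)$ if $\gamma<1$;
- $|\nu_1-s_0|\le N^{-1/3}$ if $\gamma>1$.

Condition on such a $\nu$. For $s=s_0+O(N^{-1/3})$ and $\ell=\ell(u)=(b_N+u)/d$, Laplace's method gives
$$
\sum_{j\ge2}e^{-(s-\nu_j)\ell}\sim Ne^{-s_0\ell}\int e^{\ell x}\mu_{sc}(dx)\sim\frac{Ne^{-d\ell}}{2\sqrt\pi\,\ell^{3/2}}\longrightarrow e^{-u}.\tag{3}
$$
The largest term of the sum tends to zero.

**Case $\gamma>1$.** Eliminate $x_1$. The variables $(x_j)_{j\ge2}$ are independent exponentials of rates $\nu_1-\nu_j$, conditioned on their sum being at most $N\gamma$. Without the conditioning, that sum is $(1/\gamma+o(1))N$ in probability. The conditioning is therefore negligible, and $x_1\sim N(\gamma-1/\gamma)$ is the largest coordinate. The Poisson limit for the others follows from independence and (3).

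**Case $\gamma<1$.** Choose $s=s_0+O(N^{-1/3})$ with $\sum_j(s-\nu_j)^{-1}=N\gamma$. The $x_j$ are independent exponentials of rates $s-\nu_j\in[c,C]$, conditioned on their sum being equal to its mean $N\gamma$.

Let $f$ be the density of the unconditioned sum. For distinct $j_1,\dots,j_k$ and $\ell_a=\ell(u_a)$, lack of memory gives
$$
\mathbb P(x_{j_a}>\ell_a\text{ for all }a\mid\nu)=\frac{f(N\gamma-\sum_a\ell_a)}{f(N\gamma)}\prod_ae^{-(s-\nu_{j_a})\ell_a}.
$$
The characteristic function of the sum is bounded in modulus by $(1+ct^2)^{-N/2}$, so the local central limit theorem holds by Fourier inversion. Since $\sum\ell_a=O(\log N)=o(\sqrt N)$, the ratio of densities tends to one.

The term $j=1$ would add only $o(1)$ to (3). Summing over distinct indices, the factorial moments therefore converge to $\prod_ae^{-u_a}$. These are the Poisson factorial moments. ∎

## 5. The resolvent at the critical scale

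From now on $z=E+\kappa\varepsilon\zeta$. From $m+1/m=z$ we get, for $z$ near $E$,
$$
\omega m(z)=1+i\varepsilon\zeta+O(\varepsilon^2|\zeta|^2).\tag{4}
$$
Define
$$
g_N(\zeta)=\omega\varepsilon^{-p}\,V^*(G(z)-m(z))V,\qquad
\|f\|_*=\sup_{\zeta\in\mathbb H}\frac{\min(1,y)^{3/2}}{(1+|\zeta|)^{3/4}}\|f(\zeta)\|.
$$
Note that $\varepsilon^{-p}=(\beta N\varepsilon/2)^{1/2}$.

**Proposition 1.** We have $\|g_N\|_*\prec1$, the sequence $\|g_N\|_*$ is tight, and $g_N\to\mathbf g$ in law for locally uniform convergence.

**Proof.** Let $\mathcal D_\alpha=\{|\zeta|\le N^\alpha,\ y\ge N^{-\alpha}\}$, where $\alpha>0$ is small depending on $p$.

*Step 1: a global bound.* Where (L1) applies, it gives $\|g_N\|\prec y^{-1/2}$. For $|z|\ge5$, (L2) and the maximum principle give $\|g_N\|\prec\varepsilon^{1/2}$.

The function $\eta|u^*Gu|$ is nondecreasing in $\eta$, because $|\partial_\eta u^*Gu|\le|u^*Gu|/\eta$. By polarization, $\|V^*GV\|\prec\eta_0/\eta$ for $\eta\le\eta_0=N^{-0.9}$. In this range $\|g_N\|\prec1/y$. Thus
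$$
\|g_N(\zeta)\|\prec\max(1,1/y)\qquad\text{simultaneously on }\mathbb H.
$$
This proves $\|g_N\|_*\prec1$. It also shows that the part of the supremum outside $\mathcal D_\alpha$ is $\prec N^{-\alpha/2}$.

*Step 2: GOE and GUE.* Write $H=U\operatorname{diag}(\mu)U^*$, with $U$ Haar distributed and independent of $\mu$. For a traceless diagonal matrix $T$, exchangeability of the rows of $U^*V$ gives
$$
\mathbb E\|V^*UTU^*V\|^2\le CN^{-2}\operatorname{Tr}T^*T.
$$
Apply this to $T=U^*(G-m_N)U$. Using $\operatorname{Tr}G^*G=N|\operatorname{Im}m_N|/\eta$ and (L3), we obtain
$$
\mathbb E\|g_N(\zeta)\|^2\le C/y\qquad\text{on }\mathcal D_{2\alpha}.\tag{5}
$$

Next realize $U^*V=Z(Z^*Z)^{-1/2}$, where $Z$ has i.i.d. standard Gaussian rows $Z_j$. With $S=Z^*Z/N\to I$, we have
$$
g_N=\omega\sqrt{\beta/2}\;S^{-1/2}\Big(\sum_jc_j(\zeta)(Z_j^*Z_j-I)\Big)S^{-1/2}+o_{\mathbb P}(1),
$$
where $c_j=\sqrt{\varepsilon/N}\,\big((z-\mu_j)^{-1}-m_N(z)\big)$.

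For fixed $\zeta$ we have $\max_j|c_j|\to0$. Moreover $m_N(z)\to\bar\omega$ in probability, locally uniformly in $\zeta$. Hence, in probability,
$$
\sum_jc_j(\zeta)\overline{c_j(\zeta')}=\frac{\overline{m_N(z')}-m_N(z)}{\kappa(\zeta-\overline{\zeta'})}+o(1)\to\frac i{\zeta-\overline{\zeta'}},
$$
$$
\sum_jc_j(\zeta)c_j(\zeta')=\frac{m_N(z')-m_N(z)}{\kappa(\zeta-\zeta')}+o(1)\to0.
$$
At $\zeta=\zeta'$ the last quotient is a derivative, and Cauchy's estimate applies.

The entries $(a,b)$ and $(c,d)$ of $Z_j^*Z_j-I$ have Hermitian covariance $\delta_{ac}\delta_{bd}+\mathbf 1_{\beta=1}\delta_{ad}\delta_{bc}$. Lyapunov's theorem, conditionally on $\mu$, shows that the finite-dimensional laws of $g_N$ converge to those of $\mathbf g$.

*Step 3: comparison.* Let $\varphi$ be a smooth function, with polynomially bounded derivatives, of finitely many values of $g_N$ at points of $\mathcal D_{2\alpha}$. We claim that replacing $H$ by an independent GOE or GUE matrix $H^G$ changes $\mathbb E\varphi$ by $O(N^{-c})$, uniformly in the points. Here $c>0$ does not depend on the small parameter $\alpha$. The claim transfers both (5) and the finite-dimensional limits to $H$.

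Differentiate $\mathbb E\varphi$ along $\sqrt s\,H+\sqrt{1-s}\,H^G$, and apply the cumulant expansion to each entry. The off-diagonal second-order terms cancel. There remain diagonal second-order terms, third-order terms, and a fourth-order remainder. Their coefficients are $O(N^{-1})$, $O(N^{-3/2})$ and $O(N^{-2})$ respectively.

Write $\lesssim$ for $\prec$ up to a factor $N^{C\alpha}$. Put $\Psi=(N\varepsilon)^{-1/2}\le CN^{-1/3}$ and $q_a=\|V^*e_a\|+\Psi$. Then
$$
\sum_aq_a\le CN\Psi,\qquad\sum_aq_a^2\le CN\Psi^2,\qquad\sum_a(q_a^3+q_a^4)\le C.
$$
For columns $u,u'$ of $V$, write $G_{ua}=u^*Ge_a$ and $G_{au'}=e_a^*Gu'$. By (L1),
$$
G_{ua},\ G_{au'}\lesssim q_a,\qquad G_{ab}-m\delta_{ab}\lesssim\Psi.
$$
A resolvent expansion shows that these bounds persist when one entry $h_{ab}\prec N^{-1/2}$ is multiplied by any factor in $[0,1]$. So they also apply in the Taylor remainder. On exceptional events we use $\|G\|\le1/\eta\le N$.

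If $\partial$ denotes a derivative in the real or imaginary part of the $(a,b)$ entry, then
$$
\partial g_N\lesssim\Psi^{-1}q_aq_b,\qquad\partial^kg_N\lesssim\Psi^{-1}(q_a^2+q_b^2)\quad(k\le4).
$$
The derivatives of $\varphi$ in its own arguments are $\lesssim1$. By the chain rule, the diagonal second-order terms are bounded by
$$
N^{-1}\sum_a\big(\Psi^{-1}q_a^2+\Psi^{-2}q_a^4\big)\lesssim\Psi+\varepsilon.
$$
The remainder is bounded by
$$
N^{-2}\sum_{a,b}\big(\Psi^{-1}q_a^2+\Psi^{-2}q_a^4+\Psi^{-4}q_a^4q_b^4\big)\lesssim\Psi+\varepsilon.
$$
The third-order terms with at least two differentiated factors of $g_N$ are bounded by
$$
N^{-3/2}\sum_{a,b}\big(\Psi^{-2}q_a^3q_b+\Psi^{-3}q_a^3q_b^3\big)\lesssim\varepsilon^{1/2}.
$$

The remaining terms contain $\partial^3g_N$ or its conjugate, multiplied by a first derivative of $\varphi$ that does not depend on $a,b$. An entry of $\partial^3g_N$ is a sum of products of four resolvent entries, with a prefactor $O(\Psi^{-1})$. Replace the two middle entries by their deterministic approximations. The total error is
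$$
\lesssim N^{-3/2}\sum_{a,b}q_a^2\lesssim N^{1/2}\Psi^2\lesssim N^{-1/6}.
$$
What is left has the form $N^{-3/2}\Psi^{-1}m^2\,u^*GQGu'$, where $Q$ is deterministic with bounded entries. Thus $\|Q\|\le CN$, and the rows of $Q$ have norm $O(\sqrt N)$. Applying (L1) to each term below,
$$
u^*GQGu'=m\,u^*QGu'+m\,u^*(G-m)Qu'+\sum_a(G-m)_{ua}\,\big(Q(G-m)u'\big)_a\ \lesssim\ N+N^{3/2}\Psi^2 .
$$
This contributes $\lesssim\varepsilon^{1/2}+\Psi$, and the claim follows.

*Step 4: tightness.* Put
$$
J_N=\int_{\mathcal D_{2\alpha}}\|g_N\|^2\,\frac{\min(1,y)}{(1+|\zeta|)^{3/2}}\,dx\,dy.
$$
By (5), $\mathbb EJ_N\le C$. The mean value inequality on discs of radius $\min(1,y)/2$ bounds the part of $\|g_N\|_*$ inside $\mathcal D_\alpha$ by $C\sqrt{J_N}$. With Step 1, this shows that $\|g_N\|_*$ is tight. Montel's theorem now upgrades finite-dimensional convergence to locally uniform convergence in law. ∎

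By Skorokhod's theorem, every subsequence has a further subsequence that can be coupled so that, almost surely,
$$
g_N\to\mathbf g\ \text{ locally uniformly},\qquad\sup_N\|g_N\|_*<\infty,\qquad\|H\|\le3\ \text{ for large }N.\tag{6}
$$
In particular $\|\mathbf g\|_*<\infty$. It suffices to prove the convergence statements almost surely under (6).

We need two further properties of the limit. First, the functions $\zeta\mapsto(\zeta-\bar w)^{-1}$, $w\in\mathbb H$, lie in the Cameron–Martin space of $g$. They span a dense subspace of the holomorphic functions, so $g$ has full support. The second property is recurrence under dilations.

**Lemma 2.** Fix $x_0\in\mathbb R$ and put $\mathbf g^{(l)}(\zeta)=2^{-l/2}\mathbf g(x_0+2^{-l}\zeta)$. If $\mathbb P(\mathbf g\in\mathcal A)>0$, then almost surely $\mathbf g^{(l)}\in\mathcal A$ for infinitely many $l$.

**Proof.** By the covariance formula, $(\mathbf g^{(l)})$ is a stationary Gaussian sequence of copies of $\mathbf g$ whose correlations tend to zero. It is therefore mixing, and the ergodic theorem applies. ∎

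## 6. Proof of Theorem A

**Part 2.** For $z\in\mathbb H$,
$$
\det(z-H-tVAV^*)=\det(z-H)\det(I-tA\,V^*GV).
$$
Put $u=1/(tm(z))$. The rescaled eigenvalues in $\mathbb H$ are the zeros, with multiplicity, of
$$
\Phi^N(\zeta)=\varepsilon^{-n}\det\big(u-A-\varepsilon^p(\omega m)^{-1}Ag_N\big).
$$
When $u$ is not an eigenvalue of $A$, this factors as
$$
\Phi^N=\varepsilon^{-n}\det(u-A)\det(I-B_N),\qquad B_N=\varepsilon^p(\omega m)^{-1}(u-A)^{-1}Ag_N .
$$

By (4), $u-\omega=-\omega\varepsilon s_N$, where $s_N=\tau+i\zeta+o(1)+O(\varepsilon|\zeta|^2)$. Near $\omega$,
$$
(u-A)^{-1}=(u-\omega)^{-p}\big(R+O(|u-\omega|)\big),\qquad RA=\omega R.
$$
Write $s=\tau+i\zeta$. Under (6),
$$
\Phi^N\longrightarrow c\,s^n\det\big(I+(-\omega)^{1-p}s^{-p}R\,\mathbf g\big),\qquad c\ne0.
$$
The convergence is locally uniform away from $s=0$, and hence on all of $\mathbb H$ by the maximum principle. Since $(-\omega)^{1-p}\mathbf g\overset d=\mathbf g$, the limit has the law of $c\,\Phi_\tau$, jointly in $\tau$.

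We must also exclude zeros at large $|\zeta|$. Choose $\delta$ small and $L$ large. For $|z-E|<\delta$ and $|\zeta|\ge L$ we have $|s_N|\ge|\zeta|/2$. If also $y\ge y_0$, then
$$
\|B_N\|\le C(y_0)\,\|g_N\|_*\,|\zeta|^{3/4-p}<1,
$$
once $L$ exceeds a random constant independent of $N$. So $\Phi^N$ has no zeros there.

The same estimate holds for $\Phi_\tau$. It is therefore not identically zero, and it has finitely many zeros in $y\ge y_0$. Hurwitz's theorem completes the proof of part 2.

**Part 3.** All eigenvalues satisfy $|z|\le C$. For such $z\in\mathbb H$ with $|z-E|\ge\delta$, the hypothesis keeps $u$ away from the spectrum of $A$. If $y\ge y_0$, then $\|B_N\|\le C(y_0)\|g_N\|_*\,\varepsilon^{p-3/4}\to0$. So this region contains no eigenvalues for large $N$.

**Part 1.** It remains to produce infinitely many zeros. Let $k=\operatorname{rank}R\ge1$, and write $R=P_1P_2^T$ with $P_1,P_2$ of size $r\times k$.

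There is a symmetric matrix $S$ with $\det(P_2^TSP_1)\ne0$. Indeed, choose bases $(a_j)$ and $(b_j)$ of the two column spaces that begin with a common basis of their intersection. The prescription $b_i^TSa_j=\delta_{ij}$ then extends to a symmetric bilinear form.

Let $h$ be a polynomial with any prescribed number of zeros in $\mathbb H$. By full support and Lemma 2 at $x_0=1$, almost surely $\mathbf g^{(l)}\to hS$ along a subsequence. Along it,
$$
2^{-lk/2}\,\Phi_\tau(1+2^{-l}\zeta)\longrightarrow(\tau+i)^{n-kp}\,h(\zeta)^k\det(P_2^TSP_1).
$$
By Hurwitz's theorem, $\Phi_\tau$ has at least as many zeros as $h$.

**Part 4.** Put $\mathsf b_j(\zeta)=(\zeta-\zeta_j)/(\zeta-\bar\zeta_j)$. Condition on $\Phi_\tau(\zeta_1)=0$. By Gaussian regression the covariance is multiplied by $\mathsf b_1(\zeta)\overline{\mathsf b_1(\zeta')}$, as in [15]. The mean becomes
$$
\tau+i\zeta-(\tau+i\zeta_1)\frac{2iy_1}{\zeta-\bar\zeta_1}=\mathsf b_1(\zeta)\,(\tau-2y_1+i\zeta).
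$$
So the conditioned function has the law of $\mathsf b_1\Phi_{\tau-2y_1}$.

Iterate, with $\tau_j=\tau-2(y_1+\dots+y_j)$. The density of $(\Phi_\tau(\zeta_j))_{j\le k}$ at zero is
$$
\prod_j\frac{2y_j\,e^{-2y_j|\tau_{j-1}+i\zeta_j|^2}}{\pi\prod_{l<j}|\mathsf b_l(\zeta_j)|^2}.
$$
Conditionally on these $k$ zeros, the variables $|\Phi_\tau'(\zeta_j)|$ are jointly distributed as
$$
(2y_j)^{-1}\,|\Phi_{\tau_k}(\zeta_j)|\prod_{l\ne j}|\mathsf b_l(\zeta_j)|.
$$
The Kac–Rice formula [1] expresses $\rho_k$ as that density times the conditional mean of $\prod_j|\Phi'_\tau(\zeta_j)|^2$. The exponent telescopes, because
$$
2y_j(\tau_{j-1}-y_j)^2=\tfrac13(\tau_{j-1}^3-\tau_j^3)-\tfrac23y_j^3 .
$$
This gives the stated formula for $\rho_k$.

If all $y_j>y$, then $k\le Y/y$. Hölder's inequality bounds the expectation in $\rho_k$ by $\prod_jC(1+Y^2+x_j^2)$, with $C$ depending on $y$ and $\tau$. After integration in the $x_j$, the function $\rho_k$ is at most $Ce^{-Y^3}$. Hence $\int\rho_k\le Ce^{-ck^3}$, which justifies inclusion–exclusion. ∎

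## 7. Proof of Theorem B

Put $W(z)=v^*G(z)v$, and parametrize time by $t=(1-\varepsilon\tau)^{-1}$ with $\tau\in(-\infty,1/\varepsilon)$. In $\mathbb H$, the eigenvalue equation $W(z)=1/(t\omega)$ becomes $F_N(\zeta)=\tau$, where
$$
F_N=\frac{1-\omega W}{\varepsilon}=f_N-g_N,\qquad f_N=\frac{1-\omega m}{\varepsilon}=-i\zeta+O(\varepsilon|\zeta|^2).
$$

The rational function $W$ is real or infinite on $\mathbb R$. So the outlier branch cannot meet $\mathbb R$ at a positive time. It defines a path $\zeta_N(\tau)$ in $\mathbb H$, and
$$
\zeta_N(\tau)\longrightarrow x_N:=\frac{\lambda_*(0)-E}{\kappa\varepsilon}\qquad\text{as }\tau\to-\infty.
$$

The obstacle identified in [5] is that no local law holds very near the real axis. We avoid it with the next lemma, which needs only a polynomial bound. It is a quantitative form of the absence of Koebe arcs for functions of moderate growth, an idea going back to MacLane [12].

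### 7.1 Deterministic confinement

**Lemma 3.** Let $I$ be an interval and let $f$ be holomorphic on $\mathbb H$, with $|f|\le Ky^{-3/2}$ on $I\times(0,1]$. Let $\Gamma\subset I\times(0,1]$ be a compact path of diameter at least $d$, where $0<d\le1$. Then
$$
\min_\Gamma\operatorname{Re}f\le256\,K\,d^{-3/2}.
$$

**Proof.** Put $h=d/4$ and $s=\min_\Gamma\operatorname{Re}f$. We may assume $s>0$. If $\Gamma$ reaches height $h$, the bound is immediate.

Otherwise a subpath $\Gamma'$ crosses a square $S=(a,b)\times(0,2h)$ from side to side, below its centre, with $[a,b]\subset I$. Let $\Omega$ be the component of $S\setminus\Gamma'$ containing the centre. Its closure avoids the bottom side of $S$.

Let $\varpi$ be the harmonic measure of the bottom side in $S$, and put
$$
\psi(\zeta)=h^{-3/2}+3\operatorname{Re}\big(e^{-i\pi/4}(\zeta-a)\big)^{-3/2}+3\operatorname{Re}\big(e^{-3i\pi/4}(\zeta-b)\big)^{-3/2}.
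$$
Each term is positive and harmonic in $S$. Since $3\cos(3\pi/8)>1$, we have $\psi\ge y^{-3/2}$ on the top and on the vertical sides.

Consequently $\operatorname{Re}f+K\psi\ge s\varpi$ on $\partial\Omega$, and hence in $\Omega$. At the centre $\varpi=1/4$, while the left side is at most $8Kh^{-3/2}$. ∎

In the next lemma we also allow $N=\infty$, meaning $\varepsilon=0$, $g_N=g$ and $F_N=F$.

**Lemma 4.** There are constants $C_0,C_1,c_0$, depending only on $\omega$, with the following property. Suppose that $K\ge1+\|g_N\|_*$, that $L=C_0K^4$ satisfies $\varepsilon L\le c_0$, and that $\|H\|\le3$ if $N<\infty$. Let $\Sigma=F_N^{-1}(\mathbb R)$.

1. Every point of $\Sigma$ on the line $y=1$ satisfies $|x|<L$ and $|F_N|\le C_1L$.
2. A path in $\Sigma\cap\{y\le1\}$ that starts on this line stays in $|x|<L+1$.

**Proof.** Consider the line $y=1$. If $|\operatorname{Re}z|\ge4$, all the numbers $(z-\mu_j)^{-1}$ lie in one cone of aperture $O(\varepsilon)$ around a real half-axis. Then $\omega W\notin\mathbb R$, so the point is not in $\Sigma$.

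On $[-4,4]$, the boundary value of $\operatorname{Im}(\omega m)$ vanishes only at $E$. Together with (4), this gives $|\operatorname{Im}f_N(x+i)|\ge c|x|$ when $|x|\ge1$ and $|\operatorname{Re}z|\le4$. For $N=\infty$ this inequality is trivial.

On $\Sigma$ we have $\operatorname{Im}f_N=\operatorname{Im}g_N$. So either $|x|<1$ or $c|x|\le CK|x|^{3/4}$. Hence $|x|<L$ if $C_0$ is large, and the bound on $|F_N|$ follows.

For part 2, suppose the path crosses $[L,L+1]\times(0,1]$. On the crossing,
$$
\operatorname{Re}(ig_N)=-\operatorname{Im}f_N=x+O(\varepsilon L^2)\ge L/2.
$$
Lemma 3 gives $L/2\le256K(L+3)^{3/4}$, which is false for large $C_0$. The left side is symmetric. ∎

The path $\zeta_N$ crosses the line $y=1$. Apply Lemma 4 backwards in time from its first crossing. This gives $|x_N|\le L+1$. Since $\|g_N\|_*\prec1$, **part 3 of Theorem B follows.**

### 7.2 The limiting trajectories

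**Lemma 5.** Almost surely $F'\ne0$ on $F^{-1}(\mathbb R)$, and every local solution of $F(\zeta(\tau))=\tau$ extends to all real $\tau$.

**Proof.** Let $\ell(y)=1/(y\log(e/y))$ for $y\le1$, and $\ell(y)=1$ for $y\ge1$. Put $\varrho(\zeta)=\ell(y)/(1+|x|)$. Since $\ell\ge1$ and $\int_0^1\ell=\infty$, the metric $\varrho\,|d\zeta|$ is complete on $\mathbb H$.

Define
$$
e(\tau)=\sum_{F(\zeta)=\tau,\ F'(\zeta)\ne0}\frac{\varrho(\zeta)^2}{|F'(\zeta)|^2}\ \le\ \liminf_{a\to0}\frac1{\pi a^2}\int\varrho^2\,\mathbf 1_{|F-\tau|<a}\,dx\,dy .
$$
The density of $F(\zeta)$ at $w$ is $\frac{2y}\pi e^{-2y|w+i\zeta|^2}$. By Fatou's lemma, for $|\tau|\le T$,
$$
\mathbb E\,e(\tau)\le C\int_0^\infty y\,\ell(y)^2\,e^{-2y(y-T-1)_+^2}\,dy<\infty .
$$
Thus $e$ is almost surely locally integrable. Every branch of simple solutions on a bounded time interval therefore has finite energy $\int\varrho^2|\dot\zeta|^2\,d\tau$.

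A zero of $F-\tau_0$ of order $k\ge2$ would produce a branch with $|\dot\zeta|\asymp|\tau-\tau_0|^{1/k-1}$, which has infinite energy. So there are no such zeros.

Finite energy also implies finite length. By completeness, each branch converges in $\mathbb H$ at any finite endpoint of its time interval. It then continues by the inverse function theorem. ∎

**Proof of part 1.** We have $F(\zeta)-\tau=-i(\zeta-i\tau)-g(\zeta)$ and $\|g\|_*<\infty$. For large $\tau$, it follows that $|g(\zeta)|<|\zeta-i\tau|$ whenever $y\ge1$ and $|\zeta-i\tau|\ge\tau/2$.

By Rouché's theorem, $F=\tau$ then has exactly one solution with $y\ge1$, and it lies in $|\zeta-i\tau|<\tau/2$. Lemma 5 extends this solution uniquely to the path $\zeta_*$.

For $\tau\le0$, a solution with $y\ge y_0$ satisfies
$$
\max(|\zeta|,|\tau|)\le|\zeta-i\tau|\le C(y_0)\|g\|_*(1+|\zeta|)^{3/4},
$$
which bounds $|\tau|$. So $\operatorname{Im}\zeta_*(\tau)\to0$ as $\tau\to-\infty$. By Lemma 4, the real part stays bounded.

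Now apply Lemma 3 to $-F$, which equals $-\tau$ along the path. The diameter of $\zeta_*([-T',-T])$ is $O(T^{-2/3})$, uniformly in $T'>T$. Hence the limit $x_*$ exists. Its law is symmetric because $\overline{g(-\bar\zeta)}\overset d=g(\zeta)$ as random functions.

To exclude atoms, fix $x_0\in\mathbb R$ and write
$$
\|f\|_1=\sup_{[-1,1]\times(0,1]}y^{3/2}|f|.
$$
Choose $K$ with $\mathbb P(\|g\|_1\le K)>0$, and then choose $s>256\cdot2^{3/2}(K+2)$.

As $a\to\infty$, the Cameron–Martin functions $is\cdot ia/(\zeta+ia)$ converge to the constant $is$ in $\|\cdot\|_1$. So $\mathbb P(\|g-is\|_1\le K+1)>0$. By Lemma 2, almost surely there are infinitely many $l$ for which
$$
\phi_l(\zeta)=2^{-l/2}F(x_0+2^{-l}\zeta)+is
$$
satisfies $\|\phi_l\|_1\le K+2$.

Suppose $x_*=x_0$. For large $l$, the rescaled trajectory contains a path of diameter at least $1/2$ in $[-1,1]\times(0,1]$. On this path $\operatorname{Im}\phi_l=s$, which contradicts Lemma 3 for $-i\phi_l$. Therefore $\mathbb P(x_*=x_0)=0$. ∎

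### 7.3 Convergence of the starting point

**Proof of part 2.** Work under (6). Lemma 4 then applies, with one value of $L$, to all large $N$.

*Identifying the outlier.* For fixed $N$, as $t\to\infty$, one eigenvalue is $t\omega+O(1)$. The others converge to the real eigenvalues of the compression of $H$ to $v^\perp$. By Lemma 4, no eigenvalue meets the line $y=1$ when $\tau>C_1L$. For all such $\tau$, the point $\zeta_N(\tau)$ is therefore the only solution of $F_N=\tau$ above this line.

*Crossing the critical window.* Fix $T>C_1L$ with $\operatorname{Im}\zeta_*(T)>1$. We have $F_N\to F$ locally uniformly, and $F'\ne0$ on the compact arc $\zeta_*([-T,T])$.

By Rouché's theorem there is $a>0$ such that, for large $N$ and all $|\tau|\le T$, the function $F_N-\tau$ has exactly one zero within distance $a$ of $\zeta_*(\tau)$. This zero converges to $\zeta_*(\tau)$ uniformly in $\tau$. At $\tau=T$ it equals $\zeta_N(T)$, so by continuity it equals $\zeta_N(\tau)$ throughout. In particular,
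$$
\zeta_N(-T)\longrightarrow\zeta_*(-T).
$$

*Reaching the real axis.* Fix $d\in(0,1/2)$ and let $I=[x_*-1,x_*+1]$. By (6) there is a finite $K'$ such that $|F_N|\le K'y^{-3/2}$ on $I\times(0,1]$ for all large $N$. Enlarge $T$ so that
$$
T>256K'd^{-3/2}\qquad\text{and}\qquad|\zeta_*(-T)-x_*|<d.
$$
Then $|\zeta_N(-T)-x_*|<d$ for large $N$.

Suppose $\zeta_N$ were at distance $2d$ from $x_*$ at some time before $-T$. It would then contain a subpath in $I\times(0,1]$, of diameter at least $d$, on which $-F_N\ge T$. Lemma 3 forbids this.

Hence $|x_N-x_*|\le2d$ for all large $N$. Since $d$ is arbitrary, $x_N\to x_*$. ∎
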